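\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\fm}{\mathfrak{m}}
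\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Decidable Doob--Martin boundaries]{Decidability of the Doob--Martin boundary\\ of a hereditary class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 60J50, secondary 03D35, 05C35, 60C05}
\keywords{Doob--Martin compactification, binary tree, P\'olya urn, graph limit, flag algebra, hereditary class, Hilbert's tenth problem}

\begin{abstract}
Many Markov chains that grow a combinatorial object, among them the P\'olya urn and R\'emy's chain of binary trees, are reversed in time by deleting a uniformly chosen point. The states of such a chain form a hereditary class of relational structures, and its Doob--Martin boundary is the space of limits of substructure densities. We determine all hereditary classes, in every finite signature, for which an algorithm can decide whether a linear inequality between densities holds on the boundary.

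There are just two possibilities. Either the boundary is a finite union of polynomial images of simplices, as for an urn, and the problem is decidable. Or the boundary is infinite-dimensional, the valid inequalities for one fixed sample size cannot even be recursively enumerated, and the corresponding finite-dimensional projection of the boundary is not semialgebraic. The first possibility occurs exactly when only polynomially many structures of each size can have positive limiting density. The undecidability theorems of Hatami and Norine for graphs and of Chen, Lin, Ma and Wei for tournaments are two instances of this classification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{S:intro}

R\'emy's algorithm \cite{Rem} grows a rooted, planar, binary tree one leaf at a time and keeps it uniformly distributed among the trees of its size. Viewed backward in time, the chain discards a uniformly chosen leaf at each step. Evans, Gr\"ubel and Wakolbinger \cite{EGW} showed that large trees converge in the Doob--Martin compactification of this chain exactly when the subtrees spanned by finitely many random leaves converge in law. They represented the limits by measured $\bR$-trees together with a rule for telling left from right.

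Two comparisons guide their work. One is with the P\'olya urn, which is reversed by discarding a uniformly chosen added ball and has boundary $[0,1]$. The other is with the theory of dense graph limits \cite{Lov}. Urns, trees and graphs fit into a single scheme. Take a class $\cC$ of finite relational structures that is closed under deleting points. Record for each large member of $\cC$ the \emph{density} of every small structure, that is, the probability of seeing it in a random sample of the appropriate size. The possible limits of these densities form a compact space $\partial\cC$. It is the Doob--Martin boundary of any chain with state space $\cC$ that is reversed by uniform deletion, and it is also the space studied by Razborov's flag algebras \cite{Raz}.

A representation theorem lists the points of a boundary. It leaves open which values finitely many densities can take together, or which linear inequalities they satisfy. In probabilistic terms, the second question asks which laws the chain can have at a fixed time after it has been conditioned at infinity. In combinatorial terms, it is the general asymptotic extremal problem for $\cC$. For binary trees such problems are investigated in \cite{CSW,BP}.

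For the urn, the question is whether a given polynomial is nonnegative on $[0,1]$, and an algorithm answers it. For the class of all graphs, Hatami and Norine \cite{HN} proved that no algorithm does. Their theorem was followed by analogues for weighted graphs \cite{BRW}, for tournaments \cite{CLMW} and for symmetric functions in several groups of variables \cite{ABDR}. Debus and Schabert \cite{DS} recently reached symmetric functions in one group of variables, a setting that corresponds to set partitions. Each of these results uses constructions suited to its own class. Moreover, undecidability does not pass formally to a subclass, which has fewer counterexamples, or to a larger class, which has fewer valid inequalities.

Our main result, Theorem~\ref{T:main}, settles the question for every hereditary class in every finite relational signature. \emph{The validity of rational linear inequalities on $\partial\cC$ is decidable if and only if $\partial\cC$ is finite-dimensional.} This happens if and only if every finite-dimensional projection of $\partial\cC$ is semialgebraic, and if and only if the number of $n$-point structures that can have positive limiting density is bounded by a polynomial in $n$. The boundary is then covered by the images of finitely many urns, each with finitely many colors. In all other cases Hilbert's tenth problem is encoded in the densities of one fixed sample size. The classification appears to be new even for classes of graphs. It puts R\'emy's chain on the undecidable side, together with threshold graphs, triangle-free graphs, partial orders, permutations, words and order types of planar point sets.

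The proof has three stages.

(i) In Sections~\ref{S:templates} and~\ref{S:twins} we approximate the boundary by \emph{templates}, which are structures assembled from finitely many homogeneous blocks. If boundedly many distinguishable blocks suffice, then everything reduces to real algebra. Otherwise we need to know that distinguishable blocks can be told apart by samples of bounded size. Here we build on the monomorphic decompositions of Pouzet and Thi\'ery \cite{PT} and of Oudrar and Pouzet \cite{OP}.

(ii) In Section~\ref{S:integers} we describe two ways of finding integers in a continuous object. One uses the multiplicities of the eigenvalues of a matrix, and is a variant of the theorem of \cite{DS}. The other uses the frequencies in the sine series of a measure on $[0,1]$. As in \cite{HN}, penalty terms control the departure from the intended configuration.

(iii) In Sections~\ref{S:hypergraph} and~\ref{S:cases} we show that every class with an infinite-dimensional boundary contains one of these two sources of integers. Ramsey's theorem yields a configuration that detects either the order of points on a line or ties between them. The configuration depends on auxiliary points that a density has no way of naming. We give the auxiliary points almost all of the mass and the part of interest a small mass $\epsilon$, and then isolate that part with an error that is an arbitrarily high power of $\epsilon$. The resulting inequality fails on $\partial\cC$ if a given Diophantine equation has a solution. If there is no solution, it holds for \emph{all} structures, so no further information about $\cC$ is needed.

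\section{Background on sampling and Doob--Martin boundaries}\label{S:background}

Fix a finite relational signature $L$ and a bound $\varrho\ge2$ on its arities. Substructures are always induced. Let $\cS_n$ be the finite set of isomorphism types of $L$-structures with $n$ points, and put $\cS:=\bigsqcup_{n\ge0}\cS_n$. A \emph{hereditary class} is an infinite set $\cC\subseteq\cS$ that is closed under taking substructures. We do not assume that membership in $\cC$ is decidable. We write $[n]:=\{1,\dots,n\}$.

For $\bs\in\cS_m$ and $\bt\in\cS_n$ with $m\le n$, let $\den(\bs,\bt)$ be the probability that a uniformly chosen $m$-element subset of $\bt$ induces $\bs$.

\begin{definition}
The \emph{boundary} $\partial\cC$ is the compact subset of $[0,1]^{\cS}$ consisting of all pointwise limits
\[
y=\lim_{k\to\infty}\den(\,\cdot\,,\bt_k),\qquad \bt_k\in\cC,\quad \#\bt_k\to\infty.
\]
The \emph{$m$-profile} $\Pi_m(\cC)$ is its projection to $\bR^{\cS_m}$. We write $\cC_n^+$ for the set of $\bs\in\cS_n$ such that $y(\bs)>0$ for some $y\in\partial\cC$.
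\end{definition}

Call a Markov chain $(X_n)_{n\ge0}$ with $X_n\in\cS_n$ a \emph{sampling chain} if its backward transitions delete a uniformly chosen point. The states that it can reach form a hereditary class $\cC$, and its Doob--Martin kernel is
\[
\frac{\bP\{X_n=\bt\mid X_m=\bs\}}{\bP\{X_n=\bt\}}
=\frac{\den(\bs,\bt)}{\bP\{X_m=\bs\}}.
\]
Thus its Doob--Martin boundary is $\partial\cC$. The convex hull of $\Pi_m(\cC)$ consists of the laws at time $m$ of its Doob $h$-transforms; see \cite[Section~2]{EGW}.

\begin{example}
If $L$ has one unary relation, then a structure is a collection of black and white balls. The balls added to a P\'olya urn form a sampling chain, and $\partial\cS$ is an interval.
\end{example}

\begin{example}\label{E:trees}
Regard a rooted, planar, binary tree as a structure on its leaves. One relation is the left-to-right order. The other holds for distinct $x,y,z$ when the most recent common ancestor of $y$ and $z$ is not an ancestor of $x$. Substructures are then spanned subtrees, and R\'emy's chain, indexed by the number of leaves, is a sampling chain \cite[Section~4]{EGW}.
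\end{example}

\begin{definition}
A \emph{form of order $m$} is a function $f(y)=\sum_{\bs\in\cS_m}c_\bs\,y(\bs)$. It is \emph{rational} if the $c_\bs$ are, and \emph{valid on $\cC$} if $f\ge0$ on $\partial\cC$.
\end{definition}

Since $y(\bs)=\sum_{\bt\in\cS_n}\den(\bs,\bt)y(\bt)$ for $n\ge\#\bs$, any finite linear combination of densities can be rewritten as a form of any sufficiently large order.

\section{Templates and tame classes}\label{S:templates}

\begin{definition}
A \emph{template} is an $L$-structure $M$ on $I\times\bQ$, where $I$ is finite and nonempty, such that every permutation that maps each \emph{block} $B_i:=\{i\}\times\bQ$ increasingly onto itself is an automorphism. For $D\subseteq I$, let $M_D$ be the substructure on $B_D:=D\times\bQ$. For $d\in\bN_0^I$, let $M(d)\in\cS$ be the common type of the subsets with $d_i$ points in $B_i$ for each $i$. The template is \emph{admissible} for $\cC$ if every $M(d)$ lies in $\cC$.
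\end{definition}

Whether a relation holds on a tuple depends only on the blocks of its entries and on how entries in the same block compare. Hence there are only finitely many templates with a given index set.

A probability vector $z$ on $I$ defines
\[
y_{M,z}(\bs):=\bP\{M(d)=\bs\},
\]
where $d$ is multinomial with parameters $\#\bs$ and $z$. This is a polynomial in $z$ with integer coefficients. If $M$ is admissible, then $y_{M,z}\in\partial\cC$, because it is the limit of $\den(\,\cdot\,,M(\lfloor nz\rfloor))$.

\begin{lemma}\label{L:dense}
A type $\bs\in\cS_m$ lies in $\cC_m^+$ if and only if $\bs=M(d)$ for some admissible $M$ and some $d$. The points $y_{M,z}$ with $M$ admissible are dense in $\partial\cC$.
\end{lemma}

\begin{proof}
If $\bs=M(d)$, then $y_{M,z}(\bs)>0$ for uniform $z$. Conversely, suppose that $\bt_k\to y$ and $y(\bs)>0$, and take $[m]$ as the ground set of $\bs$. The embeddings of $\bs$ into $\bt_k$ make up a proportion of all $m$-tuples that is bounded away from zero. By a theorem of Erd\H{o}s \cite{Erd}, such a set of tuples contains a product $S_1\times\dots\times S_m$ with factors of any prescribed size once $k$ is large. The factors are disjoint since embeddings are injective. Order each of them.

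By the product Ramsey theorem \cite{GRS}, we may shrink the $S_i$, keeping them as large as we please, so that whether a relation holds on a tuple from their union depends only on which $S_i$ contain its entries and on how entries in the same $S_i$ compare. This rule defines a template $M$ with $M(1,\dots,1)=\bs$. One template arises for arbitrarily large $S_i$, and that one is admissible.

Now let $Y_n$ be a random element of $\cS_n$ with law $y$. Then $\den(\bs,Y_n)$ has mean $y(\bs)$ and variance $O(1/n)$. Indeed, two independent $m$-subsets of an $n$-set are disjoint with probability $1-O(1/n)$, and two disjoint uniform $m$-subsets of $\bt_k$ are asymptotically independent. Hence some sequence $\bs_n\in\cC_n^+$ converges to $y$. Choose admissible $M_n$ with $M_n(1,\dots,1)=\bs_n$, and let $z$ be uniform on $[n]$. Comparing sampling with and without replacement gives $|y_{M_n,z}(\bs)-\den(\bs,\bs_n)|\le m^2/n$.
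\end{proof}

\begin{definition}
Let $e_i$, $i\in I$, be the unit vectors. Indices $i$ and $j$ are \emph{twins} if $M(d+e_i)=M(d+e_j)$ for all $d$. This is an equivalence relation, and the number of its classes is the \emph{rank} of $M$. The class $\cC$ is \emph{tame} if its admissible templates have bounded rank, and \emph{wild} otherwise.
\end{definition}

By moving one point at a time, we see that $M(d)$ depends only on the sums of the entries of $d$ over the twin classes. The sets $B_J$, for $J$ a twin class, are the monomorphic components of $M$ in the sense of \cite{PT,OP}. The next lemma, and the count of substructures that it implies, are familiar from that theory.

\begin{lemma}\label{L:recognize}
For each template there is an $n_0$ with the following property. If two finite subsets have at least $n_0$ points in $B_J$ for every twin class $J$, then any isomorphism between them respects their partitions by the sets $B_J$, possibly permuting the parts.
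\end{lemma}

\begin{proof}
For each pair of non-twins choose a vector $d$ that distinguishes them, and take $n_0$ larger than all the totals $|d|:=\sum_id_i$. Let $S$ be a subset as in the statement. Distinct $x,x'\in S$ lie in the same part if and only if $F\cup\{x\}$ and $F\cup\{x'\}$ are isomorphic for every $F\subseteq S\setminus\{x,x'\}$. Isomorphisms preserve this condition.
\end{proof}

\begin{proposition}\label{P:tame}
\begin{itemize}
\item[a)] If $\cC$ is tame, then $\partial\cC$ is the union of the images of finitely many maps $z\mapsto y_{M,z}$. Validity of rational forms is decidable, all profiles are semialgebraic, $\partial\cC$ embeds in a Euclidean space, and $\#\cC_n^+$ is bounded by a polynomial in $n$.
\item[b)] If $\cC$ is wild, then $\partial\cC$ contains topological cubes of every dimension, and $\#\cC_n^+$ grows faster than every polynomial.
\end{itemize}
\end{proposition}

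\begin{proof}
Keeping one block from each twin class changes neither the types $M(d)$ nor the points $y_{M,z}$ that a template produces. The resulting template has no two distinct twins.

(a) We need only consider admissible templates with boundedly many blocks, and these form a finite list. The union of the corresponding images is compact, so it equals $\partial\cC$ by Lemma~\ref{L:dense}. The same lemma gives the polynomial bound. Validity amounts to the nonnegativity of finitely many explicit polynomials on simplices. It is decidable, and the profiles are semialgebraic, by Tarski's quantifier elimination \cite{Tar}.

For $M,M'$ in the list, the polynomials $y_{M,z}(\bs)-y_{M',z'}(\bs)$, $\bs\in\cS$, generate an ideal of $\bR[z,z']$, and finitely many of them suffice to do so. Thus finitely many coordinates separate the points of the compact space $\partial\cC$, and they give an embedding.

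(b) Take an admissible $M$ with $N$ blocks and rank $N$. By Lemma~\ref{L:recognize}, if all entries of $d$ and $d'$ are at least $n_0$ and $M(d)=M(d')$, then $d'$ is a rearrangement of $d$. So $\#\cC_n^+\ge cn^{N-1}$ for some $c>0$ and all large $n$.

Suppose that $z,z'$ have positive entries and $y_{M,z}=y_{M,z'}$. By the law of large numbers, there are $d=nz+o(n)$ and $d'=nz'+o(n)$ with $M(d)=M(d')$. Hence $z'$ is a rearrangement of $z$. The map $z\mapsto y_{M,z}$ is therefore injective on $\{z_1>\dots>z_N>0\}$, which contains a cube of dimension $N-1$. Finally, $N$ is arbitrarily large.
\end{proof}

\section{Distinguishing between blocks}\label{S:twins}

The definition of twins involves samples of all sizes. We show that sizes bounded in terms of $L$ suffice. For points of arbitrary structures the analogous statement holds in the binary and in the ordered case, but fails for ternary relations; see \cite[Section~4]{LPSW}. In a template we can use the fact that every block is infinite.

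\begin{definition}
A subset $V$ of a structure, together with a linear order $\prec$ on $V$, is a \emph{chain} if every increasing bijection between finite subsets of $V$, extended by the identity outside $V$, is a partial isomorphism. A subset is \emph{symmetric} if each transposition of two of its points is an automorphism.
\end{definition}

Intervals of a chain, its reversal, and its traces on substructures are chains. We use two further observations.
\begin{itemize}
\item[(C1)] If a set with a binary relation $\prec$ is not a chain, then its trace on some substructure with at most $2\varrho$ points is not a chain.
\item[(C2)] Suppose that $V$ is a chain and that an infinite set $B\subseteq V$ is symmetric in the substructure obtained by deleting $V\setminus B$. Then $V$ is symmetric.
\end{itemize}
For (C1), take at most three points on which $\prec$ is not a linear order, or an offending tuple together with its image. For (C2), consider a tuple and points $x,x'\in V$. Map $x$, $x'$ and the entries of the tuple that lie in $V$ increasingly into $B$. This turns the transposition of $x$ and $x'$ into a transposition within $B$.

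The next lemma is a version for templates of the chainability of infinite monomorphic components \cite{PT}. A \emph{direction} on a block is its given order or the reverse one.

\begin{lemma}\label{L:chain}
If some chain contains $B_i\cup B_j$, then $i$ and $j$ are twins. Conversely, for distinct twins $i,j$ there is a chain that is a union of blocks and has $B_i$ as an initial and $B_j$ as a final segment, each with one of its two directions.
\end{lemma}

\begin{proof}
Two finite sets of equal size that agree outside a chain are isomorphic. This proves the first assertion.

Let $J$ be the twin class of $i$ and $j$. Choose a finite set $S$ with very many points in each block, and with different numbers of points in different twin classes. Choose $S'$ with the same numbers of points in the twin classes, but meeting only one block from each. Then $S$ and $S'$ are isomorphic, and by Lemma~\ref{L:recognize} an isomorphism maps $S\cap B_J$ onto $S'\cap B_J$. Pulling back the order of the latter set makes $S\cap B_J$ a chain in $S$.

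If $S$ is large enough, there are sets $S_k\subseteq S\cap B_k$, $k\in J$, of size $2\varrho$ that do not interlace in this order and on each of which it is monotone. To find them, first pass to large non-interlacing subsets and then to monotone subsequences. The $S_k$ prescribe an order of the blocks $B_k$, $k\in J$, and a direction on each, hence an order on $B_J$. Any $2\varrho$ points can be moved into $\bigcup_kS_k\cup(S\setminus B_J)$ by an automorphism that is increasing on every block. So $B_J$ is a chain by (C1). Reverse it if necessary, and take the interval from $B_i$ to $B_j$.
\end{proof}

\begin{proposition}\label{P:threshold}
There is an $m_0$, depending only on $L$, such that any non-twins $i,j$ of any template satisfy $M(d+e_i)\ne M(d+e_j)$ for some $d$ with $|d|\le m_0$.
\end{proposition}

\begin{proof}
Up to renaming indices, there are finitely many templates with at most $9\varrho+2$ blocks. It therefore suffices to assume that $i\ne j$ are twins in $M_D$ whenever $i,j\in D$ and $\#D\le9\varrho+2$, and to prove that they are twins in $M$.

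Suppose first that $B_i$ is symmetric in $M$. By Lemma~\ref{L:chain} and (C2), $B_i\cup B_j$ is symmetric in each such $M_D$. A tuple in a relation meets at most $\varrho$ blocks, so $B_i\cup B_j$ is symmetric in $M$, and $i,j$ are twins.

Otherwise, choose a minimal $E\subseteq I\setminus\{i\}$ such that $B_i$ is not symmetric in $M_{E\cup\{i\}}$. Then $\#E\le\varrho$. We claim the following.
\begin{itemize}
\item[($*$)] If $D\supseteq E\cup\{i\}$ and a union of blocks $V\supseteq B_i$ is a chain in $M_D$, then $V$ is disjoint from $B_E$.
\end{itemize}
If not, the set $E'$ of $k\in E$ with $B_k\not\subseteq V$ is smaller than $E$, so $B_i$ is symmetric in $M_{E'\cup\{i\}}$. Applying (C2) to the trace of $V$ on $M_{E\cup\{i\}}$ shows that $B_i$ is symmetric there too, a contradiction. Note that ($*$) and Lemma~\ref{L:chain}, with $D=E\cup\{i,j\}$, give $j\notin E$.

Let $\kappa$ be one of the four choices of directions on $B_i$ and $B_j$. Call a tuple of distinct points outside $B_E$ \emph{standard} if sending it to an increasing tuple of $B_i$, while fixing $B_E$ pointwise, is a partial isomorphism. Whether a rearrangement of a standard tuple is standard depends only on the permutation used. Some permutation destroys standardness, by the choice of $E$, and hence some adjacent transposition does. Thus there are $a,b\ge0$ such that
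\begin{itemize}
\item[($**$)] for tuples $\bar u,\bar v$ of lengths $a,b$, the tuples $(\bar u,x,x',\bar v)$ and $(\bar u,x',x,\bar v)$ are never both standard.
\end{itemize}

Let $W_\kappa$ be the set of $x\notin B_{E\cup\{i,j\}}$ such that $(\bar u,x,\bar v)$ is standard for all increasing tuples $\bar u$ in $B_i$ and $\bar v$ in $B_j$, of any lengths. For $x,x'\in W_\kappa$ put $x\prec_\kappa x'$ if $(\bar u,x,x',\bar v)$ is standard for all such $\bar u,\bar v$. Extend $\prec_\kappa$ to $V_\kappa:=B_i\cup W_\kappa\cup B_j$ by putting $B_i$ first and $B_j$ last, with the chosen directions.

Let $D\supseteq E\cup\{i,j\}$, and let $(V,\prec)$ be a chain in $M_D$ of the kind in the second part of Lemma~\ref{L:chain}, with directions $\kappa$. We show that it is the trace of $(V_\kappa,\prec_\kappa)$ on $M_D$. By ($*$), increasing tuples in $V$ are standard. Hence $V\subseteq V_\kappa$, and by ($**$) the relations $\prec$ and $\prec_\kappa$ agree on $V$. Suppose that $x\in(W_\kappa\cap B_D)\setminus V$. Take increasing tuples $(\bar u,u)$ in $B_i$ and $(v,\bar v)$ in $B_j$ of lengths $a+1$ and $b+1$. Both $(\bar u,u,x,\bar v)$ and $(\bar u,x,v,\bar v)$ are standard. As $x\notin V$, the chain property allows us to replace $v$ by $u$ in the second tuple. This contradicts ($**$).

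If none of the four pairs $(V_\kappa,\prec_\kappa)$ were a chain in $M$, then by (C1) all four would already fail in some $M_D$ with $D\supseteq E\cup\{i,j\}$ and $\#D\le\varrho+2+8\varrho$. But $i,j$ are twins in this $M_D$, so Lemma~\ref{L:chain} and the preceding paragraph show that one of the four traces is a chain. Thus some $V_\kappa$ is a chain in $M$, and $i,j$ are twins.
\end{proof}

\section{Multiplicities and frequencies}\label{S:integers}

By Matiyasevich's theorem \cite{Mat}, every recursively enumerable set of integers is the set of $a$ for which some fixed integer polynomial $P(a,x_1,\dots,x_q)$ has an integer zero. Applying this to a nonrecursive set, we fix $q\ge1$ so large that the integer polynomials in $q$ variables, of degree at most $q$ and with no zero in $\bZ^q$, do not form a recursively enumerable set.

\begin{notation}
Let $\cP$ be the space of \emph{real} polynomials in $q$ variables of degree at most $q$. Write $\|P\|$ for the Euclidean norm of the coefficients. Call $P\in\cP$ \emph{solvable} if it has a zero in $\bZ^q$, and \emph{remote} if $|P|\ge1$ on $\bZ^q$. An integer polynomial is one or the other.

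A \emph{family} of polynomials or forms, indexed by $P\in\cP$, is a linear combination of finitely many fixed rational ones whose coefficients are polynomials over $\bQ$ in the coefficients of $P$. In particular, the member of a family indexed by an integer polynomial can be computed from that polynomial.
\end{notation}

For a finite real sequence $t$ put $p_j(t):=\sum_it_i^j$. The first lemma is a variant of the result of Debus and Schabert \cite{DS}, who also bound a rounding error by a symmetric penalty term. We give a proof because we need counterexamples of a prescribed shape.

\begin{lemma}\label{L:mult}
Let $\gamma_1,\dots,\gamma_g$ be nonzero reals, with $\gamma_1$ different from all the others. There are an integer $w$ and a family $F_P$ of polynomials in $p_2,p_3,\dots$, homogeneous of weight $w$ when $p_j$ has weight $j$, such that the following hold.
\begin{itemize}
\item[a)] If $P$ is remote, then $F_P(p(t))\ge0$ for every finite real sequence $t$.
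\item[b)] If $P$ is solvable, then there is a finite sequence $(b_i)$ of positive numbers such that $F_P(p(t))<0$ for $t=(b_i\gamma_l)_{i,l}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g'$ be the number of distinct values among the $\gamma_l$, and put $k:=2qg'$. Define
\[
Q(n_1,\dots,n_k):=\prod_{\iota}P\bigl(n_{\iota(1)}-n_{\iota(2)},\dots,n_{\iota(2q-1)}-n_{\iota(2q)}\bigr),
\]
where $\iota$ runs over the injections $[2q]\to[k]$. This polynomial is symmetric, and $|Q|\ge1$ on $\bZ^k$ if $P$ is remote. For a large integer $C$, the polynomial $W(n):=C(1+\|P\|^2)^C(1+|n|^2)^C$ bounds $|\nabla Q|^2$ on $n+[-\frac12,\frac12]^k$ for all $P$ and all $n\in\bR^k$.

Put $\Delta(\xi):=\prod_a\xi_a\prod_{a<b}(\xi_a-\xi_b)$ for $\xi\in\bR^k$. When $\Delta(\xi)\ne0$, set
\[
\ell_a(x):=\frac{x}{\xi_a}\prod_{b\ne a}\frac{x-\xi_b}{\xi_a-\xi_b},\qquad
n_a:=\sum_i\ell_a(t_i)^2,\qquad
\eta_a:=\sum_i\ell_a(t_i)^2\bigl(1-\ell_a(t_i)^2\bigr)^2,
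\]
and
\[
G:=2Q(n)^2+8W(n)\sum_an_a\eta_a-1.
\]
For $u\ge0$ we have $\dist(u,\{0,1\})\le2u|1-u|$. Summing this over $u=\ell_a(t_i)^2$ and using the Cauchy--Schwarz inequality gives $\dist(n_a,\bZ)^2\le4n_a\eta_a$. If $P$ is remote and $n^*$ is an integer vector nearest to $n$, then
\[
1\le Q(n^*)^2\le2Q(n)^2+2W(n)|n-n^*|^2\le G+1.
\]
So $G\ge0$.

Now $G$ is a polynomial in $p_2(t),p_3(t),\dots$ whose coefficients are rational functions of $\xi$ with powers of $\Delta$ as denominators. It has weight zero if each $\xi_a$ has weight one. Choose $N\ge1$ such that $\Delta^{2N-2}G$ is a polynomial, and define
\[
F_P:=\sum_{i_1,\dots,i_k}\bigl(\Delta^{2N}G\bigr)\Big|_{\xi=(t_{i_1},\dots,t_{i_k})}.
\]
Each $\xi_a$ has exponent at least two in every monomial of $\Delta^{2N}G$, and the summation replaces $\xi_a^j$ by $p_j$. Thus $F_P$ is a family of the required kind, with $w=2N\deg\Delta$. Terms with $\Delta=0$ vanish, and (a) follows.

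For (b), write a zero of $P$ as $(n_1-n_2,\dots,n_{2q-1}-n_{2q})$ with positive integers $n_a$. Choose $\beta_1,\dots,\beta_{2q}>0$ so that the products $\beta_a\gamma_l$ take $k$ distinct values, and let $(b_i)$ contain $n_a$ copies of $\beta_a$. Then $\beta_a\gamma_1$ has multiplicity $n_a$ in $t$. In a term with $\Delta\ne0$, the vector $\xi$ enumerates the $k$ values of $t$. There every $\eta_a$ is zero and $Q$ is evaluated at the vector of multiplicities, where it vanishes. So $G=-1$ in all such terms.
\end{proof}

We turn to frequencies. Put $\lambda_k:=(\pi k)^{-2}$. For $j\ge1$ and a finite measure $\sigma$ on $[0,1]$, set
\[
g_j(s,t):=2\sum_{k\ge1}\lambda_k^j\sin(\pi ks)\sin(\pi kt),\qquad
\fm_j(\sigma):=\iint g_j\,d\sigma\,d\sigma=\sum_{k\ge1}w_k\lambda_k^j,
\]
where $w_k:=2\bigl(\int\sin(\pi ks)\,\sigma(ds)\bigr)^2$. Here $g_1(s,t)=s\wedge t-st$ is the Green function of the interval, and $g_{j+1}(s,t)=\int_0^1g_j(s,u)g_1(u,t)\,du$. By induction, $g_j$ is a rational polynomial on $\{s\le t\}$. Since it is symmetric, there is a rational polynomial $G_j$ with
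\begin{equation}\label{E:green}
g_j(s,t)=G_j(s,t,s\wedge t).
\end{equation}

\begin{lemma}\label{L:freq}
There is a family $H_P$ of polynomials in $\fm_1,\fm_2,\dots$, homogeneous of degree $3q+1$, such that the following hold.
\begin{itemize}
\item[a)] If $P$ is remote, then $H_P(\fm(\sigma))\ge0$ for every $\sigma$.
\item[b)] If $P$ is solvable, then $H_P(\fm(\sigma))<0$ for some absolutely continuous probability measure $\sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Q(n_1,\dots,n_{3q})$ be the product of
\[
P(n_1-n_2-n_3,\dots,n_{3q-2}-n_{3q-1}-n_{3q})
\]
over all permutations of the $3q$ variables. For $t=(t_0,\dots,t_{3q})$ put
\[
Z_a(t):=Q\bigl((t_a/t_b)_{b\ne a}\bigr)^2+(10t_a-1)^2-\tfrac12,\qquad
Z(t):=\prod_at_a^N\prod_{a<b}(t_a-t_b)^2\prod_aZ_a(t).
\]
For large $N$, $Z$ is a symmetric polynomial divisible by $\prod_at_a$. Obtain $H_P$ from $Z$ by replacing each monomial $\prod_at_a^{j_a}$ by $\prod_a\fm_{j_a}$. Then, with absolute convergence,
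\begin{equation}\label{E:series}
H_P(\fm(\sigma))=\sum_{k_0,\dots,k_{3q}\text{ distinct}}w_{k_0}\cdots w_{k_{3q}}\,Z(\lambda_{k_0},\dots,\lambda_{k_{3q}}).
\end{equation}
If $k_a\ge2$, then $10\lambda_{k_a}<0.26$, and so $Z_a>0$. If $k_a=1$, then $Q$ is evaluated at the integers $k_b^2$, and so $Z_a>0$ when $P$ is remote. This proves (a).

Every integer $x$ equals $(k+1)^2-k^2-l^2$, where $l$ is any large integer such that $x+l^2$ is odd and $k=(x+l^2-1)/2$. Therefore, if $P$ is solvable, there are distinct integers $k_1,\dots,k_{3q}\ge2$ with $Q(k_1^2,\dots,k_{3q}^2)=0$. Let $\sigma$ have density proportional to
\[
\sin(\pi s)+\frac{1}{k_1+\dots+k_{3q}}\sum_{a=1}^{3q}\sin(\pi k_as).
\]
This is nonnegative because $|\sin(\pi ks)|\le k\sin(\pi s)$ on $[0,1]$. The nonzero terms of \eqref{E:series} come from the rearrangements of $(1,k_1,\dots,k_{3q})$. In each of them one factor $Z_a$ equals $(10/\pi^2-1)^2-\frac12<0$, and all other factors are positive.
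\end{proof}

The minimum in \eqref{E:green} is not a polynomial. However, the minimum of the measures of two nested sets is the measure of their intersection, and a failure to be nested can be penalized.

\begin{lemma}\label{L:robust}
Given probability spaces $X,U$ and a measurable $R:X\times U\to[0,1]$, put
\begin{gather*}
\phi(x):=\int R(x,u)\,du,\qquad J(x,x'):=\int R(x,u)R(x',u)\,du,\\
\tilde\fm_j:=\iint G_j\bigl(\phi(x),\phi(x'),J(x,x')\bigr)\,dx\,dx',\\
\delta:=\iint\bigl(\phi(x)-J(x,x')\bigr)\bigl(\phi(x')-J(x,x')\bigr)\,dx\,dx'.
\end{gather*}
There is an integer $C$, depending only on the family $H_P$, such that for every remote $P$
\begin{equation}\label{E:robust}
H_P(\tilde\fm)^3+C(1+\|P\|^2)^C\,\delta\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Since $0\le J(x,x')\le\phi(x)\wedge\phi(x')\le1$, we have
\[
\iint\bigl(\phi(x)\wedge\phi(x')-J(x,x')\bigr)^2\,dx\,dx'\le\delta\le1.
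\]
Let $\sigma$ be the law of $\phi$. Each $G_j$ is bounded and Lipschitz on $[0,1]^3$. So $\tilde\fm_j$ and $\fm_j(\sigma)$ are bounded by a constant $c_j$ and differ by at most $c_j\sqrt\delta$. Lemma~\ref{L:freq}(a) now gives $H_P(\tilde\fm)\ge-c(1+\|P\|^2)^c\sqrt\delta$ for some constant $c$. Cube this inequality and use $\delta^{3/2}\le\delta$.
\end{proof}

\section{An invariant hypergraph associated with a wild class}\label{S:hypergraph}

By an \emph{$r$-hypergraph} we mean a measurable space $\Omega$ with a symmetric measurable function $h:\Omega^r\to\{0,1\}$. No condition is imposed at tuples with repeated entries.

Fix a type $\bu\in\cS_r$. A finite structure $\bt$ becomes a hypergraph if we let $h_\bt$ indicate the tuples of distinct points that induce $\bu$. The index set of a template becomes one through
\[
h_M(i_1,\dots,i_r):=\ind\{M(e_{i_1}+\dots+e_{i_r})=\bu\}.
\]
We say that $(\Omega,h)$ is \emph{realizable} in $\cC$ if the restriction of $h$ to each finite subset of $\Omega$ is the pullback of $h_M$, for some admissible $M$, under some map into the index set of $M$.

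\begin{definition}
An \emph{expression} is built from rational constants and terms $h(x_1,\dots,x_r)$ in $r$ distinct variables by sums, products and integration over variables. It is \emph{closed} if it has no free variables. An expression can be evaluated on any hypergraph equipped with a probability measure. Families of closed expressions are defined in the same way as families of forms.
\end{definition}

\begin{lemma}\label{L:translate}
For each family $\Phi_P$ of closed expressions there is a family $f_P$ of forms, all of the same order, such that the following hold for every $P$.
\begin{itemize}
\item[a)] If $\Phi_P\ge0$ on all finite hypergraphs with uniform measure, then $f_P$ is valid on $\cS$.
\item[b)] If $\Phi_P<0$ for some probability measure on a hypergraph that is realizable in $\cC$, then $f_P$ is not valid on $\cC$.
\end{itemize}
\end{lemma}

\begin{proof}
After renaming variables, $\Phi_P=\int\Psi_P\,dx_1\cdots dx_m$, where $\Psi_P$ is a polynomial in terms $h(x_{l_1},\dots,x_{l_r})$ with distinct $l_1,\dots,l_r$. For $\bs\in\cS_m$, let $c_\bs$ be the average of $\Psi_P$, computed with $h_\bs$, over the $m!$ enumerations of $\bs$. Put $f_P(y):=\sum_\bs c_\bs y(\bs)$.

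On $h_\bt$ with uniform measure, $\Phi_P=f_P(\den(\,\cdot\,,\bt))+O(1/\#\bt)$. This gives (a). On $h_M$ with measure $z$, we have $\Phi_P=f_P(y_{M,z})$. To see this, draw $i_1,\dots,i_m$ independently from $z$, pick distinct points $x_l\in B_{i_l}$, and average over rearrangements.

In (b), the mean value of $\Phi_P$ under the empirical measure of $n$ independent samples tends to the given negative value. So $\Phi_P<0$ for some finitely supported measure. Its image $z$ on the index set of a suitable admissible template satisfies $f_P(y_{M,z})<0$.
\end{proof}

For a finite set $\Sigma$, we say that $(s,a)\in\bR\times\Sigma$ has \emph{position} $s$ and \emph{sort} $a$. A hypergraph on $\bR\times\Sigma$ is \emph{invariant} if its value on a tuple depends only on the sorts of the entries and on the order relations, including equalities, between their positions.

\begin{proposition}\label{P:invariant}
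If $\cC$ is wild, then for some $2\le r\le m_0+1$ and some $\bu\in\cS_r$ there is an invariant $r$-hypergraph on $\bR\times[r]$ that is realizable in $\cC$ and is not a function of the sorts alone.
\end{proposition}

\begin{proof}
Call the function $h_M(i,\,\cdot\,)$ the \emph{row} of $i$. By Proposition~\ref{P:threshold}, two indices that have equal rows for every $\bu$ with at most $m_0+1$ points are twins. There are finitely many such $\bu$, so for one of them admissible templates have arbitrarily many distinct rows. Its size $r$ is at least two.

Start from $2^n$ indices with distinct rows. At step $\lambda\in[n]$, choose a tuple $(i(\lambda,2),\dots,i(\lambda,r))$ at which the remaining rows do not all agree. Keep the indices that give a majority value, and let $i(\lambda,1)$ be one of the others. Then, for $\lambda<\lambda'$,
\begin{equation}\label{E:spread}
h_M\bigl(i(\lambda,1),i(\lambda,2),\dots,i(\lambda,r)\bigr)\ne h_M\bigl(i(\lambda',1),i(\lambda,2),\dots,i(\lambda,r)\bigr).
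\end{equation}
Pull $h_M$ back to $[n]\times[r]$. By Ramsey's theorem there is a set of positions, of size tending to infinity with $n$, on which the value of a tuple depends only on its sorts and its order relations. There are finitely many such rules, so one occurs for arbitrarily large sets. It defines a realizable invariant hypergraph on $\bR\times[r]$, and by \eqref{E:spread} the sorts do not determine its values.
\end{proof}

The last tool turns approximate values into indicators.

\begin{lemma}\label{L:round}
Let $V\subset[0,1]\cap\bQ$ be finite, $v\in V$ and $K\in\bN$. There is a rational polynomial $\theta$ that maps $[0,1]$ into itself and satisfies
\[
\theta(t)=\ind\{v'=v\}+O(|t-v'|^K)\qquad\text{for each }v'\in V.
\]
\end{lemma}

\begin{proof}
Choose a rational polynomial $\ell$ that vanishes on $V\setminus\{v\}$ and has $\ell(v)=1$ and $\ell'(v)=0$. For a large integer $N$ we have $\ell(t)^2\le1+N(t-v)^2$ on $[0,1]$. Then $\ell(t)^2(1-(t-v)^2)^N$ maps $[0,1]$ into itself and has the right values on $V$. Compose it $K$ times with $t\mapsto3t^2-2t^3$, which preserves $[0,1]$ and fixes $0$ and $1$ with derivative zero.
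\end{proof}

\begin{notation}\label{N:round}
We will evaluate expressions under measures $\mu_\epsilon:=(1-\epsilon)\mu_0+\epsilon\nu$, and write $\Phi^\epsilon$ for the value of $\Phi$. Uniformly in the free variables, $\Phi^\epsilon=\Phi^0+O(\epsilon)$.

Suppose that $\Phi$ has values in $[0,1]$ on every hypergraph, and that on a certain set of arguments $\Phi^0$ has values in a finite set $V\ni v$ of rationals. Given $K$, write $[\Phi=v]$ for the expression $\theta(\Phi)$. It has values in $[0,1]$ on every hypergraph, and on that set of arguments
\begin{equation}\label{E:round}
[\Phi=v]^\epsilon=\ind\{\Phi^0=v\}+O(\epsilon^K),
\end{equation}
with no error when $\epsilon=0$. The expression $[\Phi=v]$ does not depend on $\nu$. We use in particular
\[
D(x,x'):=\int\bigl(h(x,\bar u)-h(x',\bar u)\bigr)^2\,d\bar u,\qquad \tau:=[D=0].
\]
Here and below, $\bar u$ stands for as many further variables as are needed to fill the $r$ places of $h$.
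\end{notation}

\section{Order and ties}\label{S:cases}

Throughout this section $\cC$ is wild and $h$ is the hypergraph from Proposition~\ref{P:invariant}.

\begin{definition}
We say that $h$ \emph{sees order} if some tuple has two entries, each alone at its position and with no entry positioned between them, such that exchanging their positions changes the value of $h$.
\end{definition}

\begin{example}
Consider trees whose leaves hang from a single spine. Let the position of a leaf be its depth and its sort be the side on which it hangs. Three leaves at distinct depths span the tree $(\bullet,(\bullet,\bullet))$ exactly when the one nearest the root hangs to the left. This hypergraph sees order. By contrast, disjoint unions of cliques give a hypergraph with $r=2$ that only records whether two positions are equal.
\end{example}

\begin{proposition}\label{P:reduction}
There is a family $f_P$ of forms, all of the same order, such that $f_P$ is valid on $\cS$ if $P$ is remote, and is not valid on $\cC$ if $P$ is solvable.
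\end{proposition}

By Lemma~\ref{L:translate}, it suffices to construct a suitable family of closed expressions. In both parts of the proof, $\mu_0$ and $K$ are independent of $P$. Only $\nu$ and the required smallness of $\epsilon$ depend on a solution.

\begin{proof}[Proof when $h$ sees order]
By invariance there are sorts $a,b$ and points $c_3,\dots,c_r$, with positions outside $[-1,2]$, such that for $s,t\in(-1,2)$ the number
\begin{equation}\label{E:order}
h\bigl((s,a),(t,b),c_3,\dots,c_r\bigr)
\end{equation}
has one value when $s<t$ and the other when $s>t$. Symmetry of $h$ forces $a\ne b$. Put
\[
A:=(-1,2)\times\{a\},\qquad U:=(0,1)\times\{b\}.
\]
Call $A$, $U$ and the singletons $\{c_l\}$ \emph{pieces}. All arguments below lie in their union. Let $\mu_0$ be a mixture, with positive rational weights still to be chosen, of the point masses at the $c_l$ and the uniform distribution on $((-1,0)\cup(1,2))\times\{a\}$.

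We first isolate $U$. Consider a tuple with no repeated positions in $(-1,2)$ and at most one entry in $U$. By symmetry and invariance, its value is determined by the $c_l$ that occur in it, with multiplicities, and by the number of its entries in $A$. If there is an entry in $U$, the entries in $A$ on its two sides must be counted separately. Consequently $D^0(x,x')$ is a rational number that depends only on the pieces of $x$ and $x'$, and it vanishes when they coincide.

Let $u\in U$ and $x\notin U$. Then $h(x,w,c_3,\dots,c_r)$ is constant for $\mu_0$-almost every $w\in A$, whereas by \eqref{E:order} the value $h(u,w,c_3,\dots,c_r)$ depends on which side of $u$ the point $w$ lies. Thus $D^0(u,x)>0$. It follows that the expression $N(x):=\int\tau(x,x')\,dx'$ has a constant rational value $N^0$ on each piece, and that this value is zero exactly on $U$. With $\omega:=[N=0]$ we obtain
\begin{equation}\label{E:omega}
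\omega^\epsilon=\ind_U+O(\epsilon^K).
\end{equation}

Next we recover the order. Put $\psi(x,u):=\int h(x,u,\bar u)\,d\bar u$, and take $u=(t,b)\in U$ and $x$ with a position different from $t$. If $x=(s,a)\in A$, then $\psi^0(x,u)$ has one value $\alpha$ for $s<t$ and one value $\beta$ for $s>t$. If $x\notin A$, then it depends only on the piece of $x$. All these values are rational.

The difference $\alpha-\beta$ is a homogeneous polynomial in the weights of $\mu_0$. By \eqref{E:order}, the monomial formed by the weights of $c_3,\dots,c_r$ has a nonzero coefficient. We may therefore fix the weights so that $\alpha\ne\beta$. Then $R:=[\psi=\beta]$ satisfies, for each $x$ and almost every $t\in(0,1)$,
\begin{equation}\label{E:R}
R^\epsilon\bigl(x,(t,b)\bigr)=\ind\{t<\phi_*(x)\}+O(\epsilon^K).
\end{equation}
Here $\phi_*(s,a)=s$ for $0<s<1$, and $\phi_*(x)\in\{0,1\}$ for all other $x$.

Take $K:=18q+8$ and put $Z:=\int\omega(u)\,du$. On any hypergraph with a probability measure $\mu$ for which $Z>0$, apply Lemma~\ref{L:robust} to $R$, using the measure $\mu$ for $x$ and the measure $Z^{-1}\omega\mu$ for $u$. Then $Z\phi$ and $ZJ$ are expressions. Multiplying the left side of \eqref{E:robust} by a sufficiently high fixed power of $Z$ gives a family $\Phi_P$ of closed expressions that vanish when $Z=0$. If $P$ is remote, then $\Phi_P\ge0$ on every hypergraph.

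Let $P$ be solvable, and take $\sigma$ from Lemma~\ref{L:freq}(b). Let $\nu$ be the average of the copy of $\sigma$ on $(0,1)\times\{a\}$ and the uniform distribution on $U$. Evaluate under $\mu_\epsilon$. By \eqref{E:omega}, $Z=\epsilon/2+O(\epsilon^K)$, and the measure for $u$ is within $O(\epsilon^{K-1})$ in total variation of the uniform distribution on $U$. By \eqref{E:R},
\[
\phi(x)=\phi_*(x)+O(\epsilon^{K-1}),\qquad J(x,x')=\phi_*(x)\wedge\phi_*(x')+O(\epsilon^{K-1}).
\]
Hence $\delta=O(\epsilon^{K-1})$. The law of $\phi_*$ is $\frac\epsilon2\sigma$ plus atoms at $0$ and $1$, and $g_j$ vanishes when either argument is $0$ or $1$. So $\tilde\fm_j=(\epsilon/2)^2\fm_j(\sigma)+O(\epsilon^{K-1})$. The left side of \eqref{E:robust} therefore equals
\[
(\epsilon/2)^{18q+6}H_P(\fm(\sigma))^3+O(\epsilon^{18q+7}).
\]
This is negative for small $\epsilon>0$, and so is $\Phi_P^\epsilon$.
\end{proof}

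\begin{proof}[Proof when $h$ does not see order]
A \emph{tie} in a tuple is a maximal set of at least two entries with a common position. To \emph{untie} it is to move these entries to distinct nearby positions without reaching any other entry. The resulting value of $h$ does not depend on their new order, since any two orders are linked by adjacent exchanges. For the same reason, $h$ is a function of the sorts on tuples without ties. By Proposition~\ref{P:invariant}, untying must sometimes change $h$.

Let $k\ge2$ be the least size of a tie whose untying changes $h$ in some tuple. Fix such a tuple. Let $a_1,\dots,a_k$ be the sorts in the tie, and let $\Sigma$ be the set of these sorts. By invariance we may suppose that the tie has its position in $(1,2)$ and that the other entries $c_{k+1},\dots,c_r$ have positions outside $[0,2]$.

The \emph{pieces} are now the sets $(0,2)\times\{a\}$, $a\in\Sigma$, and the singletons $\{c_l\}$. Let $\mu_0$ give each piece the same mass, and spread the mass of $(0,2)\times\{a\}$ uniformly over $(0,1)\times\{a\}$. The measure $\nu$ will be carried by $(1,2)\times\Sigma$. Ties in $(0,1)$ then have probability zero, and we disregard them.

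On tuples from the pieces with no tie in $(0,2)$, the value of $h$ is a function $h^\circ$ of the pieces of the entries. We regard $h^\circ$ as defined on all tuples from the pieces. It follows that $D^0(x,x')$ is rational and depends only on the pieces of $x$ and $x'$. As all pieces have positive mass, it vanishes exactly when replacing $x$ by $x'$ never changes $h^\circ$. Define
\[
S(x_1,\dots,x_k):=\iint\prod_{i=1}^k\tau(x_i,x_i')\,\bigl(h(\bar x,\bar u)-h(\bar x',\bar u)\bigr)^2\,d\bar x'\,d\bar u.
\]
This expression is symmetric and has values in $[0,1]$ on every hypergraph.

Under $\mu_0$ we have $h(\bar x',\bar u)=h^\circ(\bar x',\bar u)=h^\circ(\bar x,\bar u)$ almost everywhere on the set where the product equals one. Hence
\[
S^0(\bar x)=\prod_{i=1}^k\mu_0\{x':D^0(x_i,x')=0\}\cdot\int\bigl(h(\bar x,\bar u)-h^\circ(\bar x,\bar u)\bigr)^2\,d\bar u,
\]
and the first factor is positive. Ties of size less than $k$ can be untied without changing $h$. Therefore $S^0(\bar x)=0$ unless all the $x_i$ have one position $s\in(1,2)$. In that case $S^0(\bar x)$ is a rational number that depends only on their sorts, since $\mu_0$ puts no mass on positions in $(1,2)$. Let $\Gamma\subseteq\Sigma^k$ be the set of tuples of sorts for which it is positive. This set is symmetric. It contains $(a_1,\dots,a_k)$, because $\bar u=(c_{k+1},\dots,c_r)$ has positive probability.

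Define a symmetric nonnegative matrix indexed by $\Sigma$ through
\[
\gamma(a,a'):=(\#\Sigma)^{1-k}\,\#\{\bar a\in\Sigma^{k-2}:(a,a',\bar a)\in\Gamma\}.
\]
It is nonzero and all its off-diagonal entries are positive, since every sort in $\Sigma$ occurs among $a_1,\dots,a_k$. By the Perron--Frobenius theorem its largest eigenvalue $\gamma_1$ is positive and simple. Let $\gamma_1,\dots,\gamma_g$ be its nonzero eigenvalues, with multiplicity. Take $F_P$ and $w$ from Lemma~\ref{L:mult}, and put $K:=(k-1)w+1$.

Following \cite{BRW}, we obtain power sums from cycles. Set
\begin{gather*}
T(x,x'):=\int\bigl(1-[S=0]\bigr)(x,x',x_3,\dots,x_k)\,dx_3\cdots dx_k,\\
\tilde p_j:=\int T(x_1,x_2)T(x_2,x_3)\cdots T(x_j,x_1)\,dx_1\cdots dx_j,\qquad j\ge2,
\end{gather*}
and $\Phi_P:=F_P(\tilde p)$. On a hypergraph with $n$ points and uniform measure, the $\tilde p_j$ are the power sums of the eigenvalues of the real symmetric matrix $T/n$. So $\Phi_P\ge0$ there if $P$ is remote.

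Let $P$ be solvable, and take $(b_i)$ and $t=(b_i\gamma_l)$ from Lemma~\ref{L:mult}(b). By homogeneity we may rescale so that the numbers $z_i:=b_i^{1/(k-1)}$ sum to one. Choose distinct $s_i\in(1,2)$, and let $\nu$ put mass $z_i/\#\Sigma$ at $(s_i,a)$ for each $a\in\Sigma$. By \eqref{E:round}, $T^\epsilon$ agrees $\mu_\epsilon$-almost everywhere, up to $O(\epsilon^K)$, with the kernel of an operator on $L^2(\mu_\epsilon)$ that acts on functions on $\{s_i\}\times\Sigma$ by the matrix $(\epsilon z_i)^{k-1}\gamma$ and is zero otherwise. Consequently $\tilde p_j^{\,\epsilon}=\epsilon^{(k-1)j}p_j(t)+O(\epsilon^K)$, and
\[
\Phi_P^\epsilon=\epsilon^{(k-1)w}F_P(p(t))+O(\epsilon^{(k-1)w+1}).
\]
This is negative for small $\epsilon>0$.
\end{proof}

\section{The dichotomy}\label{S:main}

We can now assemble the classification.

\begin{theorem}\label{T:main}
For a hereditary class $\cC$ in a finite relational signature, the following are equivalent.
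\begin{itemize}
\item[a)] It is decidable whether a rational form is valid on $\cC$.
\item[b)] The rational forms that are valid on $\cC$ are recursively enumerable.
\item[c)] Every profile $\Pi_m(\cC)$ is semialgebraic.
\item[d)] The boundary $\partial\cC$ is homeomorphic to a subset of a Euclidean space.
\item[e)] The number $\#\cC_n^+$ is bounded by a polynomial in $n$.
\item[f)] The class $\cC$ is tame.
\end{itemize}
If they hold, then $\partial\cC$ is a finite union of polynomial images of simplices. If they fail, then for every sufficiently large $m$ the valid rational forms of order $m$ are not recursively enumerable, and $\bZ$ is first-order definable in the real field expanded by the convex hull of $\Pi_m(\cC)$.
\end{theorem}

\begin{proof}
By Proposition~\ref{P:tame}(a), condition (f) implies all the others, as well as the description of $\partial\cC$. Suppose that $\cC$ is wild. Then (d) and (e) fail by Proposition~\ref{P:tame}(b).

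Take the family $f_P$ from Proposition~\ref{P:reduction}. It can be written with any sufficiently large order $m$. An integer polynomial $P\in\cP$ has no integer zero if and only if $f_P$ is valid on $\cC$. By the choice of $q$, the valid rational forms of order $m$ are not recursively enumerable. So (a) and (b) fail.

For $a,b\in\bR$ let $P_{a,b}(x):=b(x_1-a)$. If $a\in\bZ$, this polynomial is solvable for every $b$. If $a\notin\bZ$, it is remote for large $b$. Hence
\[
a\in\bZ\iff\text{for every $b\in\bR$ there is a $y\in\Pi_m(\cC)$ with }f_{P_{a,b}}(y)<0.
\]
The same holds with the convex hull in place of $\Pi_m(\cC)$, and $f_{P_{a,b}}(y)$ is a polynomial in $(a,b,y)$. This proves the last assertion. Since $\bZ$ is not semialgebraic, quantifier elimination shows that neither $\Pi_m(\cC)$ nor its convex hull is. So (c) fails.
\end{proof}

For Markov chains the criterion is a matter of counting states.

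\begin{corollary}
The Doob--Martin boundary of a sampling chain satisfies the conditions of Theorem~\ref{T:main} if and only if the number of states that the chain can occupy at time $n$ is bounded by a polynomial in $n$.
\end{corollary}

\begin{proof}
We have $\bP\{X_m=\bs\}=\bE[\den(\bs,X_n)]$ for $n\ge m$. If this probability is positive, there are arbitrarily large states in which $\bs$ has at least that density, and a convergent subsequence shows that $\bs\in\cC_m^+$. So $\cC_m^+$ is the set of all states at time $m$.
\end{proof}

\begin{example}
The number of states of R\'emy's chain grows exponentially. Thus, for all large $m$, the possible laws at time $m$ of the infinite R\'emy bridges of \cite{EGW} form a compact convex set that is not semialgebraic, and no algorithm decides whether a rational half-space contains it.
\end{example}

\begin{example}
In each of the following classes, every member can be turned into an admissible template by replacing its points with blocks, and the number of members grows faster than every polynomial: graphs, triangle-free graphs, bipartite graphs, interval graphs, cographs, threshold graphs, tournaments, partial orders, set partitions, permutations, words over two or more letters, and order types of planar point sets in general position. Cliques, independent sets or monotone runs serve as blocks, and for order types one uses short, nearly straight convex arcs. All of these classes are wild.

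Complete multipartite graphs with a bounded number of parts form a tame class. So do planar graphs, whose boundary is a single point. The latter example shows why condition (e) counts $\cC_n^+$ and not all members of $\cC$.
\end{example}

When a class is specified by finite data, one can find out on which side of the dichotomy it lies.

\begin{corollary}
Fix $L$. Given a finite list of forbidden substructures defining a hereditary class $\cC$, it is decidable whether $\cC$ is tame.
\end{corollary}

\begin{proof}
Let $s\ge\varrho$ bound the sizes of the forbidden structures. Admissibility of a template can be checked on its substructures with at most $s$ points. Call a template with index set $[s]\times[r]$ a \emph{seed} if it has three properties: it is admissible; its restrictions to $\Lambda\times[r]$ and $\Lambda'\times[r]$ agree under the increasing bijection whenever $\#\Lambda=\#\Lambda'$; and \eqref{E:spread} holds for some $\bu\in\cS_r$, with $i(\lambda,a)=(\lambda,a)$. We claim that $\cC$ is wild exactly when there is a seed with $r\le m_0+1$, which is a finite check.

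Suppose that $\cC$ is wild. In the proof of Proposition~\ref{P:invariant} we can make the indices $i(\lambda,a)$ distinct by cutting blocks into intervals at irrational points. Color each set of at most $s$ positions by the template that it induces. Ramsey's theorem then gives a seed.

Conversely, a seed extends to a template on $[n]\times[r]$, for any $n\ge s$, whose restriction to every $s$ positions is a copy of the seed. This is well defined because a relation involves at most $\varrho\le s$ positions. The extension is admissible, and it has rank at least $n$ by \eqref{E:spread}.
\end{proof}

\begin{remark}
By condition (b), no sound proof system with mechanically checkable proofs establishes all valid inequalities of a wild class. This applies in particular to sum-of-squares certificates in its flag algebra. The proof shows more: such a system must miss some $f_P$ that is valid for all $L$-structures, however much it is allowed to assume about $\cC$. Hatami and Norine \cite{HN} discovered this incompleteness for graphs. By Theorem~\ref{T:main}, it occurs for precisely those classes whose boundary is infinite-dimensional.
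\end{remark}

\begin{thebibliography}{CLMW24}

\bibitem[ABDR23]{ABDR}
J.~Acevedo, G.~Blekherman, S.~Debus, and C.~Riener, \emph{The wonderful geometry of the Vandermonde map}, arXiv:2303.09512.

\bibitem[BRW22]{BRW}
G.~Blekherman, A.~Raymond, and F.~Wei, \emph{Undecidability of polynomial inequalities in weighted graph homomorphism densities}, arXiv:2207.12378.

\bibitem[BP24]{BP}
D.~Brosch and D.~Puges, \emph{Getting to the root of the problem: sums of squares for limits of trees}, arXiv:2404.12838.

\bibitem[CLMW24]{CLMW}
H.~Chen, Y.~Lin, J.~Ma, and F.~Wei, \emph{Undecidability of polynomial inequalities in tournaments}, arXiv:2412.04972.

\bibitem[CSW17]{CSW}
\'E.~Czabarka, L.~A. Sz\'ekely, and S.~Wagner, \emph{Inducibility in binary trees and crossings in random tanglegrams}, SIAM J. Discrete Math. \textbf{31} (2017), 1732--1750.

\bibitem[DS26]{DS}
S.~Debus and R.~Schabert, \emph{Hilbert's 17th problem for symmetric functions: undecidability and a counterexample}, arXiv:2611.16690.

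\bibitem[Erd64]{Erd}
P.~Erd\H{o}s, \emph{On extremal problems of graphs and generalized graphs}, Israel J. Math. \textbf{2} (1964), 183--190.

\bibitem[EGW17]{EGW}
S.~N. Evans, R.~Gr\"ubel, and A.~Wakolbinger, \emph{Doob--Martin boundary of R\'emy's tree growth chain}, Ann. Probab. \textbf{45} (2017), 225--277; version with corrigenda, arXiv:1411.2526.

\bibitem[GRS90]{GRS}
R.~L. Graham, B.~L. Rothschild, and J.~H. Spencer, \emph{Ramsey theory}, second ed., Wiley, 1990.

\bibitem[HN11]{HN}
H.~Hatami and S.~Norine, \emph{Undecidability of linear inequalities in graph homomorphism densities}, J. Amer. Math. Soc. \textbf{24} (2011), 547--565.

\bibitem[LPSW18]{LPSW}
C.~Laflamme, M.~Pouzet, N.~Sauer, and R.~Woodrow, \emph{Siblings of an $\aleph_0$-categorical relational structure}, arXiv:1811.04185.

\bibitem[Lov12]{Lov}
L.~Lov\'asz, \emph{Large networks and graph limits}, American Mathematical Society, 2012.

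\bibitem[Mat93]{Mat}
Yu.~V. Matiyasevich, \emph{Hilbert's tenth problem}, MIT Press, 1993.

\bibitem[OP14]{OP}
D.~Oudrar and M.~Pouzet, \emph{D\'ecomposition monomorphe des structures relationnelles et profil de classes h\'er\'editaires}, arXiv:1409.1432.

\bibitem[PT13]{PT}
M.~Pouzet and N.~M. Thi\'ery, \emph{Some relational structures with polynomial growth and their associated algebras I: Quasi-polynomiality of the profile}, Electron. J. Combin. \textbf{20} (2013), no.~2; arXiv:1402.3090.

\bibitem[Raz07]{Raz}
A.~A. Razborov, \emph{Flag algebras}, J. Symbolic Logic \textbf{72} (2007), 1239--1282.

\bibitem[R\'em85]{Rem}
J.-L. R\'emy, \emph{Un proc\'ed\'e it\'eratif de d\'enombrement d'arbres binaires et son application \`a leur g\'en\'eration al\'eatoire}, RAIRO Inform. Th\'eor. \textbf{19} (1985), 179--195.

\bibitem[Tar51]{Tar}
A.~Tarski, \emph{A decision method for elementary algebra and geometry}, second ed., University of California Press, 1951.

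\end{thebibliography}

\end{document}
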